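# Knapsack in Almost $n/\varepsilon$ Time, and Lossless Reductions to $(\min,+)$-Convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic FPTAS for 0-1 Knapsack running in time $(n/\varepsilon)^{1+o(1)}$, and a deterministic exact algorithm running in time $(n\,w_{\max})^{1+o(1)}$. The best previous bounds that are near-linear in $1/\varepsilon$ or in $w_{\max}$ had a factor $n^{3/2}$. We also show that if $(\min,+)$-convolution has exponent $\alpha$, then Knapsack can be solved in time $\tilde O(n)+w_{\max}^{\alpha+o(1)}$ and approximated in time $\tilde O(n)+(1/\varepsilon)^{\alpha+o(1)}$. Earlier reductions lost part of the saving $2-\alpha$. The exact algorithms extend to integer programs with a fixed number of constraints. Finally, we lower the exponent of weak approximation from $7/4$ to $3/2$.

## 1. Introduction

In Knapsack we are given $n$ items with positive integer weights $w_i$ and profits $p_i$, and a capacity $W$. We seek a most profitable set of weight at most $W$. An FPTAS returns a feasible set of profit at least $(1-\varepsilon)\mathrm{OPT}$. A *weak* approximation has the same profit guarantee but may have weight up to $(1+\varepsilon)W$.

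### Previous work

Deng, Jin and Mao [DJM] brought additive combinatorics to Knapsack and gave an FPTAS with running time $\tilde O(n+\varepsilon^{-2.2})$. Chen, Lian, Mao and Zhang [CLMZ1] and Mao [Mao] improved this to $\tilde O(n+\varepsilon^{-2})$. Bringmann [Bri2] and Jin [Jin] gave exact algorithms running in time $\tilde O(n+w_{\max}^2)$. Two main questions remained.

*Does each item need only near-linear time in $1/\varepsilon$ or $w_{\max}$?* The best bounds of this form are $\tilde O(n^{3/2}/\varepsilon)$, due to Chan [Cha], and $\tilde O(n^{3/2}w_{\max})$, due to He and Xu [HX]. Reaching $O(n/\varepsilon)$ was open even for weak approximation [CLMZ3].

*Is Knapsack any harder than $(\min,+)$-convolution?* Let $\alpha\in[1,2]$ be any number such that the $(\min,+)$-convolution of integer sequences of length $k$ takes time $k^{\alpha+o(1)}$, times a polynomial in the bit length. Alman and Vassilevska Williams [AV] showed that some $\alpha<2$ works. Wang's 3SUM algorithm gives $\alpha=1.96014$ (see [Zho]). The known transfers lose part of this saving:

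- Zhou [Zho] obtains the exponent $4(3-\alpha)/(8-3\alpha)$ in $w_{\max}$, and $1.961$ by separate tuning for the current $\alpha$.
- Chen, Lian, Mao and Zhang [CLMZ4] obtain the exponent $1+\alpha/2$ in $1/\varepsilon$, currently $1.981$.

For bounded integer programs with $m$ constraints and entries at most $\Delta$, Chen, Mao and Zhang [CMZ2] obtain the exponent $2m$ in $\Delta$, up to an arbitrarily small constant. The preprint [EF] uses fast convolution to get a polynomial saving over this. The best bound for weak approximation is $\tilde O(n+\varepsilon^{-7/4})$ [CLMZ3].

### Results

As in [Zho, CLMZ4], input integers are assumed to be polynomially bounded, in $n/\varepsilon$ or $n\Delta$ respectively.

**Theorem 1.** Knapsack has a deterministic FPTAS running in time $(n/\varepsilon)^{1+o(1)}$.

**Theorem 2.** Fix $m$. Let $A\in\mathbb Z^{m\times n}$ have entries of absolute value at most $\Delta$. Then $\min\{c^{\mathsf T}x: Ax=b,\ 0\le x\le u,\ x\in\mathbb Z^n\}$ can be solved

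(a) deterministically in time $(n\Delta^m)^{1+o(1)}$;

(b) in time $\tilde O(n)+\Delta^{m\alpha+o(1)}$, by a deterministic reduction to convolution.

Both bounds hold for 0-1 and Bounded Knapsack, with $m=1$ and $\Delta=\min(w_{\max},p_{\max})$.

**Theorem 3.** Knapsack has

(a) a randomized FPTAS running in time $\tilde O(n)+(1/\varepsilon)^{\alpha+o(1)}$;

(b) a randomized weak approximation scheme running in time $\tilde O(n)+(1/\varepsilon)^{3/2+o(1)}$.

This answers both questions up to subpolynomial factors, which we do not reduce to polylogarithmic ones. The current FPTAS exponent drops from $1.981$ to $1.9602$. In Theorem 2(b) the point is that no saving is lost, whatever $\alpha$ turns out to be. Its numerical gain over [Zho] is small, and we make no numerical comparison with [EF].

### Method and credit

The exact algorithm covers the possible sums by cells adapted to the linear relaxation. In each cell it lowers a cost threshold until the cheap items acquire additive structure. An exchange argument shows that few other items need to change. The structured items are lifted to a new lattice and handled recursively.

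This architecture is shared with the Subset Sum algorithms of Jin and Mao [JM] and of Chen, Mao and Zhang [CMZ1], and especially with [CMZ2]. Those papers use reserves of equal-sum blocks, lattice lifts and Macbeath regions. We use none of their results, and prove a version in which everything outside the dynamic program takes almost linear time.

Theorem 1 needs a further dichotomy. Either a small loss of profit pays for all rounding costs, or the cell can be charged to a change of slope of a convex function.

Theorem 3 finds an approximate period of the profits and then applies the densification that [DJM] used for Partition. It also draws on the sparse/dense dichotomy of [CLMZ2] and the random splitting of [Bri1].

## 2. Conventions and tools

Let $N=2^\ell$ be a sufficiently large polynomial in $n\Delta$ or $n/\varepsilon$, and put $K=2^{\lceil \ell^{0.95}\rceil}$. We write

$$L\ \text{ for any quantity } 2^{O(\ell^{3/4})},\qquad P\ \text{ for any quantity } 2^{O(\ell^{0.8})}.$$

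As with $O$-notation, the constants vary between occurrences. They never depend on the recursion depth. All lattices have dimension $d=O(\ell^{0.05})$. Thus $L^d=P$ and $P^{O(\ell^{0.05})}\le K=N^{o(1)}$.

Items carry vectors $v_i\in\mathbb Z^d$. We identify sets with indicator vectors and write $Vx=\sum_i x_iv_i$. Items with equal vectors form a *type*. To *flip* an item is to change its membership in a set. A *signed sum* uses distinct items with coefficients $\pm1$. For an origin-symmetric convex body $C$, let $\#C=|C\cap\mathbb Z^d|$, and let $\|\cdot\|_C$ be the norm with unit ball $C$.

**(T1) Counting.** For a positive integer $k$, any translate of $kC$ has at most $(2k)^d\,\#C$ lattice points. Indeed, two such points that are congruent modulo $2k$ differ by $2k$ times a lattice point of $C$.

**(T2) Geometry.** Given a separation or optimization oracle for a convex body $D$, the ellipsoid method finds a point $\lambda$ and a centered ellipsoid $E$ with $\lambda+E\subseteq D\subseteq\lambda+O(d^{3/2})E$ [GLS]. For our bodies this takes $\operatorname{polylog}N$ oracle calls.

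For symmetric $C$, LLL reduction then gives a basis of $\mathbb Z^d$ and a coordinate box between $C$ and $2^{O(d)}C$ [Bab]. So we can estimate $\#C$ within a factor $P$, and enclose any translate of $LC$ in a box with at most $P\,\#C$ lattice points. Tables are stored on such boxes. Shortest and closest lattice vectors can be found in time $L$ [Kan].

**(T3) Steinitz lemma.** Vectors of norm at most $1$ with sum $u$ can be ordered so that every prefix sum has norm at most $2d+\|u\|$. This is [GS], applied after subtracting the mean.

**(T4) Adding flips.** Suppose a table stores one set per position, and we have at most $N$ flips, each applicable to every stored set. At each position we want a set at least as cheap as any obtained by at most $f$ flips. We consider only collections of flips whose subcollections all stay in the box.

It suffices to keep the $f$ cheapest flips of each vector. Bellman's dynamic program then uses one pass per flip.

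Alternatively, number the flips and split them into residue classes modulo each of the first $f^2\ell$ primes. Some prime separates any given $f$ flips. Adding at most one flip from a class is one $(\min,+)$-convolution, and a box flattens to an array with $2^{O(d)}$ padding. So $\operatorname{poly}(f,\ell)$ convolutions suffice, and each resulting entry uses $\operatorname{poly}(f,\ell)$ flips.

## 3. Lifting

In this section there are at most $N$ items. Their vectors are nonzero and lie in a symmetric convex body $U$ with $\#(K^2U)\le N$. By the pigeonhole principle,

$$\text{any $\ell+1$ items have a nonempty signed sum equal to }0.\tag{1}$$

**Lemma 4.** There is $\beta=L$ with the following property. Given at least $\beta q$ items, we can find the vector $g$ of one of them and $q$ disjoint *blocks*, each with at most $\beta$ items and signed sum $g$. The time is $L$ per type, or $L$ per item if the blocks are listed.

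*Proof.* We first find a vanishing signed sum among any $T=4^k$ vectors, where $k=O(\sqrt\ell)$ and $k(k-1)>2\ell$. We use Karmarkar–Karp differencing [KK].

By (T2), mixed-radix encoding gives a linear map to $\mathbb Z$ that is injective on the lattice points of $TU$ and bounded there by $N^2$. Take absolute values of the codes. Given $4^j$ numbers in $[0,M]$, sort them, take the differences of disjoint adjacent pairs, and keep the smaller half. This leaves $4^{j-1}$ numbers, each at most $M/4^{j-1}$. After $k$ rounds, the remaining integer is less than $1$, so it is $0$.

A *pile* is an item vector together with disjoint blocks having that signed sum. Suppose there are $M$ items. For some power of two $\nu$, at least $M/(2\nu(\ell+1))$ types have at least $\nu$ items. Each such type gives a pile of $\nu$ singleton blocks.

Fix a prime $Q=\Theta(2^{\ell^{3/4}})$. Place $TQ$ piles on the grid $\{1,\dots,T\}\times\mathbb F_Q$. Find a vanishing signed sum on each of the $Q^2$ lines $y=ax+b$. Some pile occurs in at least $Q/T$ of these sums. Lines through that pile are otherwise disjoint, and each of these sums yields $\nu$ disjoint blocks for its vector. We obtain one pile with $\nu\lceil Q/T\rceil$ blocks.

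Do this for disjoint groups of piles, and repeat until fewer than $TQ$ piles remain. There are $O(\ell^{1/4})$ rounds. Each round divides the total number of blocks by at most $2T^2$ and multiplies their size by at most $T$. Any final pile therefore has at least $M/L$ blocks, each of size at most $L$. ∎

Put $\theta=1/(16\beta\ell^2)$ and $\eta=\theta/(4\ell)$.

**Lemma 5 (lifting).** Let $|\cdot|$ be a norm, and let the items $I$ have weights $\omega_i\ge|v_i|$. In the time of Lemma 4 we can compute:

- a lattice $\Gamma$ of rank at most $\ell^{0.05}$, with a Euclidean norm $|\cdot|_\Gamma$;
- a homomorphism $\pi:\Gamma\to\mathbb Z^d$;
- a set $I'\subseteq I$ with lifts $v_i'\in\Gamma$, where $\pi v_i'=v_i$ and equal vectors have equal lifts;
- sets $B\subseteq Z\subseteq I$.

They have the following properties.

(a) $|\pi z|\le\ell|z|_\Gamma$, and every nonzero $z\in\Gamma\cap\ker\pi$ has $|z|_\Gamma>\eta$.

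(b) Each $i\in I'$ has $\omega_i\le K^{-5}$ and $|v_i'|_\Gamma\le\ell K^{-5}$. If $x\in[0,1]^I$ and $\sum\omega_ix_i\le L$, then
$$\sum_{i\in I'}x_i|v_i'|_\Gamma\le L,\qquad \sum_{i\notin I'}x_i\le LK^5.$$

(c) $\omega(Z)\le1/8$. Given $z\in\Gamma$ with $|z|_\Gamma\le\eta$ and a set $F$ of at most $K^2$ items, we can find $B'\subseteq Z$ such that $VB'-VB=\pi z$ and $B\triangle B'$ avoids $F$.

*Proof.* We maintain generators $g_1,\dots,g_k$ with *levels* $q_1,\dots,q_k$, and a rational subspace $H$ of the kernel of $z\mapsto\sum z_jg_j$. Give $\mathbb R^k$ the norm $(\sum z_j^2/q_j^2)^{1/2}$. Let $\Gamma$ be the image of $\mathbb Z^k$ in $\mathbb R^k/H$, with the quotient norm and the induced map $\pi$.

After adding a generator we *reduce*: while $\Gamma\cap\ker\pi$ has a nonzero vector of norm at most $\eta$, add an integer representative of it to $H$. Neither operation increases the norm of an existing lift.

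For $q=K^5,2K^5,\dots,N$, repeat the following step while more than $2\beta q$ items with $\omega_i\le1/q$ have no lift of norm at most $\ell/q$:

> Apply Lemma 4 to those of these items that are not yet in $Z$. Add the resulting vector as a generator of level $q$, and put $2\lfloor\theta q\rfloor$ of its blocks into $Z$.

At the end, $I'$ consists of the items with $\omega_i\le K^{-5}$ that have a lift of norm at most $\ell K^{-5}$. Such a lift is unique because $2\ell K^{-5}<\eta$.

Each level has at most $\ell$ generators. Otherwise, by (1), one of them would be a signed sum of at most $\ell$ earlier ones, and would already have had a short lift. Hence $k\le\ell^2$. At level $q$ we have $|Z|\le q/8$, so Lemma 4 applies. Also $\omega(Z)\le2\theta\beta k\le1/8$.

To bound the rank $d'$ after a reduction, take $d'$ independent generator images. Their combinations with coefficients in $\{0,\dots,K\}$ are within distance $\eta$ of each other. So they have distinct images in $K^2U$, and $K^{d'}\le N$. All the lattice computations therefore fall under (T2).

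Part (a) follows from $|g_j|\le1/q_j$ and the reduction rule.

For (b), fix a level $q$. Apart from $x$-mass at most $(L+2\beta)q$, all items lie in $I'$ and satisfy $|v_i'|_\Gamma\le\ell/q$. Taking $q=K^5$ gives the second bound. Summing over the levels gives the first.

For (c), let $B$ contain the positive part of half the blocks of each generator, and the negative part of the other half. Flipping a whole block changes the sum by $-g_j$ or $+g_j$, respectively.

The integer vectors spanning $H$ have Gram–Schmidt lengths at most $\eta$. Nearest-plane rounding [Bab] therefore gives an integer representative of $z$ of norm at most $\eta(1+\ell/2)\le\theta/2$. Its coordinates satisfy
$$|z_j|\le\theta q_j/2\le\lfloor\theta q_j\rfloor-K^2.$$
So enough blocks avoid $F$. ∎

**Seeding.** Suppose $e\in U\cap\mathbb Z^d$, $S\ge K^5$ and $|e|\le1/S$. We may begin with $e$ as a generator of level $S$. Its blocks are $2\lfloor\theta S\rfloor$ new *dummy* items of weight $1/S$, all with vector $e$ or all with vector $-e$. They belong to $Z$ but not to $I$. The proof is unchanged. Now $e$ has a lift $e'$ with $|e'|_\Gamma\le1/S$, and every $B'$ in (c) contains between $\theta S/3$ and $S$ dummies.

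## 4. Nodes, prices and exchanges

### Nodes

Every item has a fixed integer *true cost* $\hat c_i$. We require the true costs to be *generic*:

- items of the same type have distinct true costs;
- no nonempty signed sum of the true costs of at most $\ell+1$ items of distinct types vanishes.

To arrange this, sort each type by cost. If the $j$-th item of the $k$-th type has original cost $c$, give it true cost
$$M_2c+M_1\sum_{a=0}^{\ell}k^aM_0^a+j,$$
where $M_0\ll M_1\ll M_2$ have $\operatorname{polylog}N$ bits. Genericity follows from the nonsingularity of Vandermonde matrices. Strict comparisons between the original costs of sets are preserved.

A *node* consists of:

- a set $I$ of at most $N$ items, with nonzero vectors $v_i\in\mathbb Z^d$ spanning $\mathbb R^d$;
- costs $c_i\in[-1,1]$ with $\hat c_i=\gamma(c_i+\nu\cdot v_i)$, for some $\gamma\ge1$ and $\nu\in\mathbb R^d$;
- a linear map $h:\mathbb Z^d\to\mathbb Z^m$ with $\|hv_i\|_\infty\le\Delta$, a center $\tau$, and a radius $\rho\in[K^6\Delta,\infty]$.

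Let $x^0=\{i:c_i<0\}$ and $\operatorname{cost}(x)=\sum|c_i|\,|x_i-x_i^0|$. A set $X$ is *admissible* if $\operatorname{cost}(X)\le1$ and $\|hVX-\tau\|_\infty\le\rho$. A table *solves* the node if, for every admissible $X$, it contains a set with the same sum and no larger cost. Sets are stored through predecessor pointers.

Define
$$U=\operatorname{conv}\{\pm v_i\},\qquad R=\Big\{V\zeta:\zeta\in[-1,1]^I,\ \sum|c_i\zeta_i|\le1\Big\},\qquad C=\{u\in R:\|hu\|_\infty\le\rho\}.$$
Then $U\subseteq C$. The *size* of the node is $s=\#C$. Its *potential* is $\Phi=\#(K^2U)$, and we require $\Phi\le N$.

A node will always hold an interval of each sorted type. With binary search and prefix sums, the oracles needed below take $\operatorname{polylog}N$ time per type.

### Prices

Let $U^\circ$ be the polar of $U$. Define $\psi(\lambda)=\max_{x\in[0,1]^I}(\lambda\cdot Vx-\operatorname{cost}(x))$. By linear programming duality,
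$$\varphi(t):=\min_{x\in[0,1]^I}\big(\operatorname{cost}(x)+\|t-Vx\|_U\big)=\max_{\lambda\in U^\circ}\big(\lambda\cdot t-\psi(\lambda)\big).$$
Put $\operatorname{gap}(t,\lambda)=\varphi(t)+\psi(\lambda)-\lambda\cdot t$. For $G>0$, define
$$D(t,G)=\{\lambda\in U^\circ:\operatorname{gap}(t,\lambda)\le G\},\qquad \|u\|_{t,G}=\frac1G\max_{\lambda,\mu\in D(t,G)}(\lambda-\mu)\cdot u.$$
The set $D(t,G)$ is a convex body, so this is a norm.

Using (T2), choose $\lambda$ and $E$ with $\lambda+E\subseteq D(t,G)\subseteq\lambda+\ell E$. The *data at $(t,G)$* are $\lambda$ together with
$$|u|=\frac{2\ell}{G}\max_{\delta\in E}\delta\cdot u,\qquad y=\{i:c_i<\lambda\cdot v_i\},\qquad r_i=|c_i-\lambda\cdot v_i|,\qquad r(x)=\sum r_i|x_i-y_i|.$$
We call $r$ the reduced cost. We have $\|u\|_{t,G}\le|u|\le\ell\|u\|_{t,G}$ and
$$\operatorname{cost}(x)=r(x)+\lambda\cdot Vx-\psi(\lambda).\tag{2}$$

**Lemma 6.**

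(a) If $G'\ge G$, then $(G/G')\|u\|_{t,G}\le\|u\|_{t,G'}\le\|u\|_{t,G}$.

(b) If $\|u\|_{t,G}\le1/2$, then $D(t,G)\subseteq D(t+u,2G)$ and $D(t+u,G)\subseteq D(t,2G)$. Hence the norms at $(t,G)$ and $(t+u,G)$ differ by a factor of at most $2$.

(c) If $\varphi(t)\le2$, $G\le2$ and $\mu\in D(t,G)$, then $|\mu\cdot u|\le4\|u\|_{t,G}$.

(d) Suppose $\varphi(t)\le2$, $G\le1$, $x\in[0,1]^I$ and $r(x)\le LG$. Then $|Vx-t|$, $\operatorname{cost}(x)$ and $\sum|x_i-y_i|(|v_i|+|c_i|)$ are all at most $L$.

*Proof.* Choose $\lambda_0\in U^\circ$ with $\operatorname{gap}(t,\lambda_0)=0$. By convexity,
$$D(t,G)\subseteq D(t,G')\subseteq\lambda_0+(G'/G)(D(t,G)-\lambda_0).$$
This gives (a). It also gives, for every $\mu\in U^\circ$,
$$|(\mu-\lambda_0)\cdot u|\le\|u\|_{t,G}\max(G,\operatorname{gap}(t,\mu)).\tag{3}$$

For (b), put $a=\varphi(t+u)-\varphi(t)-\lambda_0\cdot u$. Then
$$a=\max_{\mu\in U^\circ}\big((\mu-\lambda_0)\cdot u-\operatorname{gap}(t,\mu)\big)\in[0,G/2]$$
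by (3). Moreover, $\operatorname{gap}(t+u,\mu)=\operatorname{gap}(t,\mu)+a-(\mu-\lambda_0)\cdot u$. Both inclusions follow from (3), and the comparison of norms then follows from (a).

For (c), apply (3) to $\mu$ and to $0$, noting that $\operatorname{gap}(t,0)=\varphi(t)$.

For (d), let $\delta\in E$. Then
$$\sum_i(|\delta\cdot v_i|-r_i)^+=\psi(\lambda+\delta)+\psi(\lambda-\delta)-2\psi(\lambda)\le2G.$$
So $\sum|x_i-y_i|\,|\delta\cdot v_i|\le2G+r(x)$. Summing over the semi-axes $\delta$ of $E$ gives $\sum|x_i-y_i|\,|v_i|\le L$.

Next, $\psi(\lambda+\delta)\ge\psi(\lambda)+\delta\cdot Vy$, so $\delta\cdot(Vy-t)\le G$. Thus $|Vy-t|\le2\ell$ and $|Vx-t|\le L$. By (2) and (c), $\operatorname{cost}(x)\le r(x)+\varphi(t)+4|Vx-t|\le L$. The same holds for $y$, and $\sum|c_i||x_i-y_i|\le\operatorname{cost}(x)+\operatorname{cost}(y)$. ∎

### The test

Let $\varphi(t)\le2$ and $G\le1$. The *test at $(t,G)$* applies Lemma 5 with $\omega_i=r_i/G+|v_i|$.

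If $|I'|\le\ell$, we replace $I'$ by $\emptyset$, which preserves Lemma 5(b), and the test *fails*.

Otherwise, let $U'=\operatorname{conv}\{\pm v_i':i\in I'\}$ and $\Phi'=|K^2U'\cap\Gamma|$. Estimate $\Phi'/\Phi$ using (T2). The test *passes* if the estimate is at least $1/K$, and fails otherwise. Passing implies $\Phi'\ge\Phi/(KP)$. Failing implies $I'=\emptyset$ or $\Phi'\le\Phi/\sqrt K$.

**Lemma 7.** The test fails if $G\le1/\gamma$.

*Proof.* Suppose that $\ell+1$ items have $r_i\le GK^{-5}$. Consider a signed sum of their vectors that vanishes. The same signed sum of their true costs has absolute value at most $(\ell+1)K^{-5}<1$, so it is zero. If two of the items have the same type, this contradicts genericity. Otherwise it does so by (1). Hence $|I'|\le\ell$. ∎

**Lemma 8 (exchange).** Suppose the test at $(t,G)$ passes. Then $|u|\le K^{-2}$ for all $u\in U$, and the following hold.

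(a) Suppose $\varphi(t')\le2$ and $\|t'-t\|_{t,G}\le1/4$. Then there is a set $Y$ with $Y\cap Z=B$, $r(Y)\le3G$ and $\|VY-t'\|_U\le d+6$. It can be found in time $L$ per item.

(b) For such a $Y$ and any set $X$ with $\|VX-VY\|_U\le K^2/2$, there are $F\subseteq X\triangle Y$ and $z\in\Gamma$ with
$$|F|\le K^2,\qquad |z|_\Gamma\le\eta/2,\qquad VX=V(Y\triangle F)+\pi z.$$

(c) In (b), some set $X'$ has $VX'=VX$ and $\operatorname{cost}(X')\le\operatorname{cost}(X)$, agrees with $X$ on $F$, and has reduced cost at most $4G$ outside $F$.

*Proof.* We start with Ruzsa's covering argument. By Lemma 5(a), the set $\Sigma=\pi(K^2U'\cap\Gamma)\subseteq K^2U$ has $\Phi'$ elements. Take a maximal family of disjoint translates of $\Sigma$ centered at lattice points of $K^2U$. There are at most $4^d\Phi/\Phi'\le K^2$ of them.

Color each lattice point of $K^2U$ by a member of the family that its own translate meets. Two points of the same color differ by $\pi z$ for some $z$ with $|z|_\Gamma\le4\ell K^{-3}$.

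If $v$ is a vertex of $U$, two of $0,v,\dots,K^2v$ have the same color. Hence $|v|\le4\ell^2K^{-3}\le K^{-2}$.

(a) Consider the convex set of pairs $(x,\sigma)\in[0,1]^I\times\mathbb R^d$ with
$$r(x)+\|\sigma\|_U-\lambda\cdot\sigma\le2G.$$
Note that $\|\sigma\|_U-\lambda\cdot\sigma\ge0$. By (2), a pair attaining $\varphi(t+u)$ has left-hand side $\operatorname{gap}(t+u,\lambda)$. By Lemma 6(b), the sums $Vx+\sigma$ therefore cover the $\|\cdot\|_{t,G}$-ball of radius $1/2$ about $t$.

Overwrite $x$ on $Z$ by $B$. This is an affine map. It moves each sum by at most $1/8$ and raises $r(x)$ by at most $G/8$. The new sums form a convex set whose $1/8$-neighborhood contains the ball. By the separating hyperplane theorem, this set contains $t'$.

For the resulting pair, $r(x)\le3G$, and (2) gives
$$\|\sigma\|_U\le\operatorname{cost}(x)+\|\sigma\|_U\le3G+\lambda\cdot t'-\psi(\lambda)\le5.\tag{4}$$
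Keeping $Vx$ and $x|_Z$ fixed, and without increasing $r$, move to a point with at most $d$ fractional coordinates. Round these coordinates to $y$ to obtain $Y$.

For the computation, use the polytope of values $(Vx+\sigma,r(x))$ with $x|_Z=B$ and $\|\sigma\|_U\le6$. It lies in $\mathbb R^{d+1}$ and has a linear-time optimization oracle. The ellipsoid method expresses a suitable point as a convex combination of vertices [GLS], which gives $x$.

(b) Order the flips leading from $Y$ to $X$ by (T3), so that all prefix sums lie in $K^2U$. Starting at the empty prefix, jump to the last prefix of the same color, take one step, and repeat. No color is revisited. So there are at most $K^2$ single steps, which form $F$, and at most $K^2$ jumps. The jumps sum to $\pi z$ with $|z|_\Gamma\le4\ell/K\le\eta/2$.

(c) Take $B'$ from Lemma 5(c). The set $Y\triangle F\triangle(B\triangle B')$ has sum $VX$, agrees with $X$ on $F$, and has reduced cost at most $4G$ outside $F$. Let $X'$ be whichever of this set and $X$ has smaller reduced cost. By (2), $\operatorname{cost}(X')\le\operatorname{cost}(X)$. ∎

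## 5. The exact algorithm

A node without items is trivial. Every other node is solved in four steps.

**Step 1: net.** By (T2), enclose the sums of all admissible sets in a box contained in a translate of $LC$. Greedily choose a maximal set of its lattice points whose differences avoid an ellipsoid lying between $U/L$ and $U$. By (T1), there are at most $Ps/\#U$ such *net points*. Discard those with $\varphi>2$. Every admissible $X$ still has a net point $t'$ with $VX\in t'+U$.

**Step 2: thresholds.** At each net point $t$, run the tests for $G=1,\frac12,\frac14,\dots$ until one fails. Let $G_t$ be the failing value, and let $|\cdot|_t$ be the Euclidean norm in the data at $(t,G_t)$.

**Step 3: cells.** Scan the net points in nonincreasing order of $G_t$, selecting each point that is not yet covered. A selected point $t$ *covers* the net points $t'$ with $|t'-t|_t\le1/8$. Its *cell* is $t+C_t$, where
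$$C_t=\{u\in C:|u|_t\le1/(40\ell)\}.$$

**Step 4: recursion.** For each selected $t$, take the data and the lift at $(t,G_t)$. Create a child with:

- items $I'$ and vectors $v_i'$, in the part of $\Gamma$ lying in their span;
- costs $(c_i-\lambda\cdot v_i)/(\kappa G_t)$, where $\kappa=L$ is the power of two in Lemma 10;
- map $h\pi$, center $\tau-hV(y\setminus I')$ and radius $2\rho$.

Solve the child. Add $y\setminus I'$ to each of its sets, and place the results in a table on $t+LC_t$. Use (T4) to apply up to $K^6$ flips of items outside $I'$. Return the union of these tables over all selected $t$.

**Lemma 9.** The cells are pairwise disjoint, and $\sum_t\#C_t\le Ps$.

*Proof.* Suppose that the cells of $t$ and of a later selected point $t'$ meet at $z$. Put $G=G_t\ge G_{t'}$. By Lemma 6(a), both $\|z-t\|_{t,G}$ and $\|z-t'\|_{t',G}$ are at most $1/(40\ell)$. Applying Lemma 6(b) twice gives $\|\cdot\|_{t,G}\le4\|\cdot\|_{t',G}$. Hence $|t'-t|_t\le1/8$, so $t'$ was covered, a contradiction.

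All cells lie in one translate of $LC$, so (T1) bounds the sum. ∎

**Lemma 10.** Let $X$ be admissible, and let its net point $t'$ be covered by $t$. Use the data at $(t,G)$ with $G=G_t$. There is a set $X'$ with $VX'=VX$ and $\operatorname{cost}(X')\le\operatorname{cost}(X)$ whose flips $J=X'\triangle y$ satisfy
$$\sum_{i\in J}(|v_i|_t+|c_i|)\le L,\qquad \sum_{i\in J\cap I'}r_i\le\kappa G,\qquad |J\setminus I'|\le K^6.$$

*Proof.* Suppose first that $G=1$. By (2) and Lemma 6(c),
$$r(X)=\operatorname{cost}(X)+\operatorname{gap}(t,\lambda)-\varphi(t)-\lambda\cdot(VX-t)\le4.$$
Take $X'=X$, and apply Lemmas 6(d) and 5(b).

Otherwise the test at $(t,2G)$ passed. Mark its data by a superscript $+$. Apply Lemma 8 to obtain $X'$ and $F$. Let $X^\circ$ be $X'$ with the coordinates in $F$ reset to $y^+$. Then $r^+(X^\circ)\le8G$, so $\|VX^\circ-t\|_{t,2G}\le L$ by Lemma 6(d). Both prices lie in $D(t,2G)$, so
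$$r(X^\circ)=r^+(X^\circ)+\operatorname{gap}(t,\lambda)-\operatorname{gap}(t,\lambda^+)-(\lambda-\lambda^+)\cdot(VX^\circ-t)\le LG.$$
Lemmas 6(d) and 5(b) now give the three bounds for $X^\circ$, with $LK^5$ in the last.

It remains to account for the at most $K^2$ items of $F$. Each has $|v_i|_t\le2\ell K^{-2}$, by Lemmas 8 and 6(a). Those in $I'$ have $r_i\le GK^{-5}$. Finally, every coordinate of $X'$ agrees with $X^\circ$ or with $X$, so
$$\sum_{i\in J}|c_i|\le\operatorname{cost}(X^\circ)+\operatorname{cost}(X)+\operatorname{cost}(y)\le L.\qquad∎$$

**Correctness.** By Lemma 10, $X'\cap I'$ is admissible for the child. So the child returns a set with the same sum and no larger cost.

We have $VX'-t\in LC_t$. The sum of any subcollection of the flips $J\setminus I'$ also lies in $LC_t$: it has norm at most $L$, it lies in $LR$, and its image under $h$ has norm at most $K^6\Delta\le\rho$. Step 4 therefore finds a set at position $VX$ that is at least as cheap as $X'$.

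**Lemma 11.** The child of $t$ has size at most $P\,\#C_t$.

*Proof.* Let $C'$ be the child's body and let $z\in C'$. Then $z=\sum\zeta_iv_i'$ with $|\zeta_i|\le1$ and $\sum r_i|\zeta_i|\le\kappa G_t$. Apply Lemma 6(d) to the point $x$ with $|x_i-y_i|=|\zeta_i|$, and then apply Lemma 5(b). We obtain
$$|\pi z|_t\le L,\qquad \pi z\in LR,\qquad |z|_\Gamma\le L.$$
Also $\|h\pi z\|_\infty\le2\rho$. By Lemma 5(a), for a suitable $L$, the map $\pi$ sends the lattice points of $C'/L$ injectively into $C_t$. Now use (T1). ∎

**Running time.** The potential drops by a factor $\sqrt K$ at each level, so the depth is $O(\ell^{0.05})$. By Lemmas 9 and 11, the total size grows by at most a factor $P$ per level. The sizes of all nodes thus sum to at most $Ks_{\rm root}$.

A node has at most $\#U$ types and at most $Ps/\#U$ net points. Its tests and its lists of flips therefore cost $K^{O(1)}s$. The points covered by $t$ lie in $t+LC_t$ and can be listed in time $P\,\#C_t$. The tables have total length $Ps$. If there are at most $n$ types, the two versions of (T4) give total time
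$$K^{O(1)}\,n\,s_{\rm root}\qquad\text{or}\qquad N^{o(1)}s_{\rm root}^{\alpha}.\tag{5}$$

**Bit lengths.** In each node we use the basis given by (T2) for $U$. Item vectors then have $O(\ell)$-bit coordinates, and the matrices of $\pi$ and $h$ have $\operatorname{polylog}N$ bits.

At a net point, $\operatorname{gap}(t,\cdot)\le2N+4$ on $U^\circ$. So $D(t,G)$ contains a translate of $GU^\circ/(2N+4)$. After halving $E$, we may therefore round $\lambda$ to $O(\ell+\log(1/G))$ binary places.

A child has $\gamma'=\gamma\kappa G_t$ and $\gamma'\nu'=\gamma(\nu+\lambda)\circ\pi$. By Lemma 7, $1\le\gamma'\le L\gamma$. Bit lengths thus grow by an additive $\operatorname{polylog}N$ per level, and Step 2 runs $\operatorname{polylog}N$ tests per point.

**Proof of Theorem 2.** Variables with zero columns are optimized directly. Regard each other variable $x_j$ as $u_j$ items, stored as one run. Sorting and prefix sums take time $\tilde O(n)$.

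At the root, use the lattice points in the span of the columns, and let $h$ be the inclusion. Put $\tau=b$, $\rho=K^6\Delta$, $\nu=0$ and $\gamma=\sum|\hat c_i|$. Every feasible solution is admissible, and $s_{\rm root}\le(3K^6\Delta)^m$.

Now apply (5). For (b), either $n\le\Delta^{3m}$, in which case $N^{o(1)}=\Delta^{o(1)}$, or the second bound in (5) is $O(n)$.

Knapsack needs one slack variable. For the parameter $p_{\max}$, minimize weight subject to a lower bound on profit, and binary search for that bound. ∎

## 6. Approximation in almost $n/\varepsilon$ time

Discard items heavier than $W$, and compute $p^*\le\mathrm{OPT}\le2p^*$ greedily. Give item $i$ the one-dimensional vector $a_i=\lfloor np_i/(\varepsilon p^*)\rfloor$, discarding it if $a_i=0$. Its true cost is its weight, perturbed as in Section 4.

It suffices to find a set that is no more costly than an optimal set and whose $a$-sum is smaller by at most $n$. The range of sums is $O(n/\varepsilon)$, so we must use this tolerance to save a factor $n$ throughout the recursion.

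### Approximate nodes

An *approximate node* has $m=1$ and $\rho=\infty$. It also has a lattice vector $e$ with $he=1$, and a *tolerance* $S$, which is a power of two. We enlarge $U$ to $\operatorname{conv}\{\pm v_i,\pm SK^{-5}e\}$, and add the segment $[-S,S]e$ to $R=C$. The vectors $v_i$ and $e$ together span the space.

A table entry records the sum of a set and an upper bound on its true cost. Let $H$ be the number of levels in the node's recursion tree. For every admissible $X$ we require an entry with recorded cost at most $\hat c(X)$ and sum $VX+je$, where $|j|\le2SH$.

At the root, take $e=1$, $\nu=0$, $\gamma=M_2(W+1)$, and $S\in(n/(2\ell),n/\ell]$. Every feasible set is admissible, and $2SH\le n$. The fractional knapsack bound gives $s=O(n/\varepsilon)$. Hence
$$s/S=O(\ell/\varepsilon)\quad\text{at the root.}\tag{6}$$

If a node has $S<K^{20}$, we forget $e$ and solve it exactly. By (5), this takes time $K^{O(1)}ns/S$. Otherwise we make the following changes to Section 5.

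**Seeded tests.** In the test at $(t,G)$, let $S'$ be the largest power of two not exceeding $\min(S,1/|e|)$. Seed Lemma 5 with $e$ at level $S'$. The prospective child receives $e'$ and tolerance $S'$, and its body $U'$ includes $\pm S'K^{-5}e'$.

Every test that we run has
$$S'\ge S/K^6.\tag{7}$$
Indeed, $|SK^{-5}e|\le2\ell$. For $G=1$ this holds because $D(t,1)\subseteq U^\circ$. For smaller $G$ it follows from Lemma 8 applied to the preceding test. Write $S_t$ for the value of $S'$ at $(t,G_t)$.

Let $\xi=(\nu+\lambda)\cdot e$. By (2),
$$\hat c(x)/\gamma=r(x)+(\nu+\lambda)\cdot Vx+\text{constant}.\tag{8}$$
Give the dummies reduced cost zero, and vector $e$ if $\xi\ge0$ or $-e$ otherwise. Deleting a dummy then lowers the right side of (8) by $|\xi|$.

Lemma 8 holds with dummies allowed in $Y$ and $X'$, with costs compared through (8). The only change is in (4), which gains at most $4\cdot\frac18$ by Lemma 6(c). Deleting the dummies from $X'$ gives Lemma 10 with
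$$\hat c(X')\le\hat c(X),\qquad VX'-VX\in[-S,S]e.$$
Lemma 9 is unchanged. Lemma 11 still holds, because $|S_te'|_\Gamma\le1$, $|S_te|_t\le1$ and $S_te\in R$.

**Coarse tables.** Put $\delta=S/K^{20}$. To *round* a lattice vector $z$, replace it by $z-(hz\bmod\delta)e$. Rounded vectors form a sublattice. If a symmetric body $Q$ contains $\delta e$, any translate of $LQ$ has at most $P\,\#Q/\delta$ points of this sublattice. To see this, add $0,e,\dots,(\delta-1)e$ to each such point and use (T1). By (7), we have $K^7\delta e\in C_t$.

In Step 1, use as net points all sublattice points with $\varphi\le2$ in the box, enlarged by $U$. There are at most $Ps/\delta$ of them.

In Step 4, round the initial positions and the flip vectors. Run Bellman's program with true costs and with a counter allowing at most $K^6$ flips. Two sets in the same state have sums differing by at most $K^7\delta\le S$ multiples of $e$.

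Thus a level adds error at most $2S$. The child's error, at most $2S_tH$ multiples of $e$, stays within $LC_t$, so the correctness argument of Section 5 applies. By Lemma 9, the work at the node, apart from solving its children and reading their tables, is $K^{O(1)}ns/S$.

One difficulty remains: a child may have $S_t\ll S$, and these losses could compound. We finish some cells without recursion, and show that the other cells with $S_t<S$ are rare.

### Terminal cells

Let $t$ be selected with $G_t<1$. Mark the data of the passing test at $G^+=2G_t$ by a superscript $+$, and let $S^+$ be its seed level. Call $t$ *terminal* if
$$\theta S^+|\xi^+|\ge32G^+.\tag{9}$$

**Lemma 12.** A terminal cell can be handled without a child, in time $K^{O(1)}n\,\#C_t/S$.

*Proof.* We use the lift from the passing test.

First we show that $K^2U\subseteq LC_t$. Let $u\in K^2U/2$. By Lemma 8, $\|u\|_{t,G^+}\le1/2$, so $|u|_t\le\ell$. Lemma 6(b,c) gives $\varphi(t+u)\le6$. Every point with $\varphi\le6$ lies in $Vx^0+12R$, so $u\in24R$. This proves the inclusion.

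Among the net points covered by $t$, choose a maximal subset whose differences avoid an ellipsoid between $K^2U/L$ and $K^2U/4$. By packing, it has at most $P\,\#C_t/\Phi$ points. For each of them, compute $Y$ by Lemma 8(a), and run the following dynamic program.

- Start, at charge zero, from the positions $\pi z$ with $z\in\Gamma$, $|z|_\Gamma\le\eta$, $\delta\mid h\pi z$, and $\pi z$ in a box enclosing $3K^2U$.
- Apply at most $K^2$ flips to $Y$, using rounded vectors. Charge $r_i^+$ for a flip that moves away from $y^+$, and zero for any other flip.

By Lemma 5(a) and (T1), there are at most $P\Phi/\delta$ starting vectors. The table has $K^{O(1)}\Phi/\delta$ states, and there are $O(n)$ items, including dummies. This gives the time bound.

Each final entry $(z,F)$ determines a set $Y\triangle F\triangle(B\triangle B')$ by Lemma 5(c). Its reduced cost is at most its charge plus $4G^+$, and it contains at least $\theta S^+/4$ dummies. Delete the dummies. Record the resulting sum and the cost bound given by (8). Both can be computed from $(z,F)$ without listing the set.

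Now let $X$ be admissible, with its net point covered by $t$. One of the sets $Y$ satisfies the hypothesis of Lemma 8(b). The resulting pair $(z,F)$, with $z$ rounded along $e'$, is considered by the program. Its charge is at most $r^+(X)$.

The entry retained in its state has no larger charge. Before the dummies are deleted, that entry has sum $VX+je$ with $|j|\le K^3\delta\le\theta S^+/8$. By (8) and (9), its recorded cost is at most
$$\hat c(X)+\gamma\Big(4G^++\frac{\theta S^+|\xi^+|}{8}-\frac{\theta S^+|\xi^+|}{4}\Big)\le\hat c(X).$$
Its final sum differs from $VX$ by at most $2S$ multiples of $e$. ∎

### The remaining cells

**Lemma 13.** Summing over the nonterminal selected points, $\sum_t\#C_t/S_t\le Ps/S$.

*Proof.* Lemma 9 handles the points with $S_t=S$. There are only $\operatorname{polylog}N$ possible pairs $(G_t,S_t)$. So fix $G$ and $S_*<S$, and consider the nonterminal points with $G_t=G$ and $S_t=S_*$. They satisfy
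$$1/(2S_*)<|e|_t\le1/S_*.$$

Consider the lattice lines $z+\mathbb Ze$. Each has at most $S_*$ points in the *half-cell* $t+C_t/2$. So this half-cell meets at least $\#C_t/(PS_*)$ lines. On the other hand, $Se\in C$ and all cells lie in one translate of $LC$, so at most $Ps/S$ lines meet any cell at all. It therefore suffices to show that each line meets at most $L$ of our half-cells.

Fix a line, and choose a point $z_t$ in each half-cell that it meets. Measure distance along the line in multiples of $e$. Let $\lambda_t$ be an optimal price at $z_t$. Then $\lambda_t\cdot e$ is a subgradient at $z_t$ of the convex function $\varphi$ restricted to the line. We establish three facts.

*The points are separated.* The cell of $t$ contains the segment of radius $S_*/(80\ell)$ about $z_t$. The cells are disjoint, so the points $z_t$ are at least $S_*/(40\ell)$ apart.

*The slope increases near each point.* By Lemma 6(b), $\|e\|_{z_t,G}\ge1/(4\ell S_*)$. Put $a=12\ell S_*$. Using the two prices that attain this norm in the dual formula for $\varphi$,
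$$\varphi(z_t+ae)+\varphi(z_t-ae)-2\varphi(z_t)\ge aG\|e\|_{z_t,G}-2G\ge G.$$
So the slope increases by at least $G/a$ within distance $a$ of $z_t$.

*All the slopes lie in an interval of length $LG/S_*$.* By Lemma 6(b), $\lambda_t\in D(t,2G)$. If $G=1$, Lemma 6(c) gives $|\lambda_t\cdot e|\le4/S_*$. If $G<1$, then $|(\lambda_t-\lambda^+)\cdot e|\le2G/S_*$. Also $S^+\ge S_*/(2\ell)$, so the failure of (9) gives $|\xi^+|\le LG/S_*$. Hence $\lambda_t\cdot e$ is within $LG/S_*$ of $-\nu\cdot e$, which does not depend on $t$.

By the first two facts, the slope increases by at least $G/a$ over every $O(\ell^2)$ consecutive points. By the third, there are at most $L$ points. ∎

**Proof of Theorem 1.** By Lemmas 11 and 13, the sum of $s/S$ grows by at most a factor $P$ per level. The depth is still $O(\ell^{0.05})$. Each node costs $K^{O(1)}ns/S$. By (6), the total time is $K^{O(1)}n/\varepsilon$.

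Among the root entries with recorded cost less than $M_2(W+1)$, return one with the largest sum. Its weight is at most $W$. Rounding the profits loses at most $n$ units, and the recursion loses at most $n$ more. Each unit is worth $\varepsilon p^*/n$, so the profit is at least $(1-2\varepsilon)\mathrm{OPT}$. Halve $\varepsilon$ at the outset. ∎

## 7. Proof of Theorem 3

This section uses only Sections 2 and 3. It is enough to achieve relative error $K^{O(1)}\varepsilon$, since we can decrease $\varepsilon$ beforehand. Assume that $1/\varepsilon$ is a power of two.

### Reduction to groups

With $p^*$ as in Section 6, discard items of profit below $\varepsilon p^*/n$. Split the rest into $O(\ell)$ classes, in each of which the profits differ by a factor of at most two.

For each class we compute a list that contains, for every subset $X$, a set of no larger weight and of profit at least $(1-K^{O(1)}\varepsilon)p(X)$. The lists are then combined by $O(\ell)$ convolutions of length $O(1/\varepsilon)$, after rounding profits to multiples of $\varepsilon p^*$.

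Fix a class and scale its profits to $[1,2]$. Sort it by increasing $w_i/p_i$, and let $y_j$ be the set of the first $j$ items. If $|X|>1/\varepsilon$, a prefix suffices, since the greedy solution loses profit at most $2$. So for each power of two $M\le1/\varepsilon$, it is enough to handle all $X$ with $p(X)\le2M$, with additive error $K^{O(1)}\varepsilon M$.

Let $j(X)$ be the largest $j$ with $p(y_j)\le p(X)$. The *deviation* of $X$ is $|X\triangle y_{j(X)}|$, which is at most $4M$. Let $k$ be the least power of two such that the deviation is below $200k$. Round $j(X)$ down to a multiple $j$ of $k$, and put $y=y_j$. We say that $X$ belongs to *group* $(k,j)$.

Relative to $y$, the set $X$ has at most $201k$ flips, and $0\le p(X)-p(y)\le2k$. If $k>1$, it has at least $30k$ additions and at least $30k$ removals, because all profits lie in $[1,2]$.

For a group, put
$$T=k/(\varepsilon M)\ge k,\qquad a_i=\lceil Tp_i\rceil\in[T,2T].$$
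An error of $k$ in $a$-units is an error of $\varepsilon M$ in profit. Only flips are rounded; the profit of $y$ is known exactly.

There are $O(M/k)$ groups for each $k\le M$. So for part (a) it suffices to spend time $N^{o(1)}T^\alpha$ per group.

For each pair $(M,k)$, we store the items of each type $a_i$ in the sorted order, with range-minimum and range-maximum structures on the weights. This takes time $\tilde O(n)$ in total.

### Finding a period

Write $\langle x\rangle$ for the distance from $x$ to the nearest integer.

**Lemma 14.** For a group, in time $K^{O(1)}T$ we can compute a set $I'$, which is an interval of each type, and a number $\xi\in[1/(4T),L/k]$. Every $X$ in the group satisfies one of the following.

(i) Some set of deviation at most $7k$ has no larger weight, and has profit in $[p(X)-506\varepsilon M,\ p(X)]$. This case is used only when $k\ge K^6$.

(ii) At most $K^7$ flips of $X$ lie outside $I'$, and its flips in $I'$ satisfy $\sum\langle\xi a_i\rangle\le L$.

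*Proof.* If $k<K^6$, take $I'=\emptyset$. Whenever $I'=\emptyset$, we take $\xi=1/T$. Assume now that $k\ge K^6$.

Choose $\lambda>0$ separating the ratios $w_i/p_i$ inside and outside $y$, and put $r_i=|w_i-\lambda p_i|$. Let $r(X)$ be the sum of $r_i$ over the flips of $X$. Then
$$w(X)=r(X)+\lambda p(X)+\text{constant}.$$

Let $G$ range over the powers of two from $1$ until $G\ge\sum r_i$. For each $G$, apply Lemma 5 with $d=1$, vectors $a_i$, norm $x\mapsto|x|/(2kT)$, and weights $\omega_i=r_i/(p_iG)+1/k$. Seed it with $e=1$ at level $k$. Call $G$ *dense* if $|Te'|_\Gamma\le\eta/2$.

*Dense values.* Suppose $G$ is dense. Ignoring dummies, we have $|Z|\le k/8$ and $\sum_{i\in Z}r_i\le G/4$. By Lemma 5(c), changes within $Z$ realize any integer of absolute value at most $2T$, up to error $k$.

Start from $y$ and overwrite $Z$ by $B$. The $a$-sum is now within $3kT$ of the target $a(X)-300k$. Apply flips of $X$ outside $Z$ that move toward the target, in increasing order of $r_i$, until the sum is within $2T$ of it. At most $3k$ flips are needed. Correct the remainder within $Z$, and call the result $X'$.

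The set $X'$ has at most $4k$ flips. Allowing for the rounding of flips,
$$-506\varepsilon M\le p(X')-p(X)\le0.$$
Thus $|j(X')-j|\le3k$, and $X'$ has deviation at most $7k$.

We retained only the cheapest $3k$ or fewer among at least $29k$ flips of $X$. So $r(X')\le r(X)/2+G/4$. It follows that $w(X')\le w(X)$ whenever $r(X)\ge G/2$. If $G=1$, this holds for every $X$, because weights are integers.

If all values are dense, then (i) always holds and we take $I'=\emptyset$. Otherwise take the largest $G$ that is not dense, together with its lift. Any $X$ that violates (i) has $r(X)\le G$, so its flips have total $\omega$-weight at most $202$. Lemma 5(b) applies to them. If $I'=\emptyset$, we are done.

*Extracting the period.* Fix $i_0\in I'$. Since $G$ is not dense and $|v'_{i_0}|_\Gamma\le\ell K^{-5}$, the vector $v'_{i_0}-a_{i_0}e'$ is a nonzero element of $\ker\pi$.

Take an LLL-reduced basis of $\Gamma\cap\ker\pi$. Its vectors are longer than $\eta$, so its coordinate functionals have norm at most $L$ [Bab]. One of these functionals is nonzero on $v'_{i_0}-a_{i_0}e'$. Since $\pi e'=1$, it extends to an integer functional $\chi$ on $\Gamma$ with $\chi(e')=0$.

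Let $\chi_0$ be $\chi$ composed with orthogonal projection onto $\ker\pi$. It has norm at most $L$. The difference $\chi-\chi_0$ vanishes on $\ker\pi$, so it equals $\xi\pi$ for some real $\xi$. Therefore
$$|\xi\,\pi z-\chi(z)|\le L|z|_\Gamma\qquad(z\in\Gamma).$$
Taking $z=e'$ gives $|\xi|\le L/k$. Taking $z=v'_{i_0}$ gives $|\xi|\ge1/(4T)$. Taking $z=v_i'$ and summing with Lemma 5(b) gives (ii). Finally, replace $\xi$ by $|\xi|$. ∎

Each use of (i) decreases $k$. After $O(\ell)$ uses, we reach a set satisfying (ii) in its own group, having lost profit $O(\ell\varepsilon M)$. So the algorithm only needs to handle sets satisfying (ii).

### Densified divide and conquer

Split $I'$ into parts indexed by the powers of two $q\le k$. Part $q<k$ contains the items with $\langle\xi a_i\rangle\in(1/(2q),1/q]$, and part $k$ contains the rest. A set satisfying (ii) has at most $Lq$ flips in part $q$.

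Fix $q$. Write the signed profit $\pm a_i$ of each flip as $b/\xi+o$, where
$$b\in\mathbb Z,\qquad |b|\le6\xi T,\qquad |o|\le1/(q\xi).$$
Round $o$ to a multiple of $k/q$. There are at most $LT/k$ resulting pairs $(b,o)$. For each pair, keep the $Lq$ flips with the smallest change in weight. Heaps and the range structures list them in time $LT$.

Assign these flips independently and uniformly to the $q$ leaves of a complete binary tree. By a Chernoff bound, with probability at least $1-1/N$, every leaf receives at most $L$ flips of a given solution. Compute the leaf tables by (T4), and merge upward by convolution.

At a level with $g$ tree nodes, round $o$ to multiples of $k/g$. The solution has at most $Lq/g$ flips below each of these nodes. So a table needs only the positions with
$$|b|\le L\xi Tk/g,\qquad |o|\le L/(g\xi).$$
Because $1/(4T)\le\xi\le L/k$, the number of such positions is at most
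$$\frac{L\xi Tk}{g}\cdot\frac{L}{\xi k}=\frac{LT}{g}.$$
Each level thus has total table length $LT$ and adds error at most $Lk$ in $a$-units.

Convert the root tables to one-dimensional tables indexed by profit, with mesh $k$, and combine the parts. Add the flips outside $I'$ using (T4). These steps take $K^{O(1)}$ convolutions of length $K^{O(1)}T$, and add error at most $K^{O(1)}k$. Subtracting the total error bound from the recorded profits makes them valid lower bounds.

The time per group is $N^{o(1)}T^\alpha$. The total is $\tilde O(n)+N^{o(1)}\varepsilon^{-\alpha}$, which is $\tilde O(n)+(1/\varepsilon)^{\alpha+o(1)}$. This proves Theorem 3(a).

### Weak approximation

We use the following theorem of Bringmann, Dürr and Polak [BDP]: the $(\min,+)$-convolution of monotone sequences of length $s$ with entries in $\{0,\dots,H\}$ takes randomized time $\tilde O(s\sqrt H)$.

Include all items of weight at most $\varepsilon W/n$. Split the classes further so that the weights in a class also differ by a factor of at most two. Lemma 14 is unchanged. When building tables, scale the weights of the class to $[1,2]$.

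At a tree level with $g$ nodes, round weights to multiples of $\varepsilon M/g$. Use $g=1$ for the final combinations within a group. The total weight error is $K^{O(1)}\varepsilon M$, and we add this bound to the recorded weights. After scaling and shifting, all table values are nonnegative integers bounded by $K^{O(1)}T$.

We next order each table by profit. If its offset range $L/(g\xi)$ is below $1/(10\xi)$, the lexicographic order on $(b,o)$ agrees with the order by profit. This remains true for sums of two positions, and flattening with padded rows preserves it. Otherwise $g\le L$, and we use a one-dimensional table of length $LT$ instead.

In either case, replace each array by its suffix minima, and drop any infinite tail. This only substitutes sets of no smaller recorded profit, and it makes the arrays monotone.

By [BDP], a group now costs $K^{O(1)}T^{3/2}$. The classes are combined by monotone convolutions of length and range $O(1/\varepsilon)$, after also rounding weights to multiples of $\varepsilon W$. Summing over the groups gives time $\tilde O(n)+(1/\varepsilon)^{3/2+o(1)}$. This proves Theorem 3(b). ∎
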